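\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Lef}{\mathbb L}
\newcommand{\MT}{\mathcal{MT}}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Pe}{\mathcal P}
\newcommand{\Or}{\mathcal O}
\newcommand{\Ic}{\mathcal I}
\newcommand{\FF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\To}{\longrightarrow}

\begin{document}
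\title[Mixed Tate motives and the icosahedron]{Mixed Tate motives over $\Z[\mu_5,1/5]$ and the projective line minus an icosahedron}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper concerns the following problem. Given a prime $p$, can one find a curve whose unipotent fundamental group generates the category of mixed Tate motives over $\Z[\mu_p,1/p]$, and write down a basis for the periods of that category? For $p=2,3$, the curve $\G_m\backslash\mu_p$ works. It fails for every $p\geq5$, and to our knowledge no substitute has been found for any such prime.

We solve the problem for $p=5$. The curve is the projective line minus the twelve vertices of an icosahedron. The basis consists of all iterated integrals of three differential forms along a single path.

\subsection{Background}
Let us recall what is known.
\begin{description}
\item[(i)] Deligne and Goncharov \cite{DG} constructed a Tannakian category $\MT(R)$ of mixed Tate motives over any ring $R$ of $S$-integers in a number field. They showed that the unipotent fundamental groupoid of $\G_m\backslash\mu_N$ is a pro-object of $\MT(\Z[\mu_N,1/N])$.
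\item[(ii)] This groupoid generates $\MT(\Z[\mu_N,1/N])$ for $N=2,3,4,8$ by Deligne \cite{De2}, for $N=1$ by Brown \cite{Br1}, and for all powers of $2$ or $3$ by Hirose \cite{Hi}. In each case there is an explicit basis of motivic periods.
\item[(iii)] Goncharov \cite{Go1} proved that it does not generate when $N\geq5$ is prime. Periods are already missing in weight two. See also \cite{Zh}.
\item[(iv)] Kupers, Rudenko and Sierra \cite{KRS} proved that the class of every framed mixed Tate motive over a number field is a linear combination of motivic multiple polylogarithms. The arguments range over the whole field, so this statement provides neither a curve with prescribed good reduction nor a basis.
\end{description}

\subsection{Level five}
Throughout the paper we write
$$\zeta=e^{2\pi i/5},\qquad \varphi=\frac{1+\sqrt5}{2},\qquad R=\Z[\zeta,1/5].$$
Let $\Hc=\bigoplus_{n\geq0}\Hc_n$ be the ring of effective motivic periods of $\MT(R)$, graded by weight (\S\ref{sectPeriods}).

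\begin{thm}\label{thmBasis}
Let $\gamma$ be any path from $\varphi^{-1}$ to $\zeta$ in $\C\backslash\{0,1,\varphi\}$, for example the straight line. For every $n\geq0$, the $3^n$ motivic iterated integrals
\begin{equation}\label{basis}
\int^{\mm}_{\gamma}\frac{du}{u-c_1}\cdots\frac{du}{u-c_n},\qquad c_1,\ldots,c_n\in\{0,1,\varphi\},
\end{equation}
form a basis of the $\Q$-vector space $\Hc_n$.
\end{thm}

After a change of coordinate, the four punctures $0,1,\varphi,\infty$ and the two endpoints of $\gamma$ become vertices of Klein's icosahedron
$$\Ic=\{0,\infty\}\ \cup\ \varphi^{-1}\mu_5\ \cup\ (-\varphi)\mu_5\ \subset\ \Pro^1(\Q(\zeta)).$$
Let $\vec 1_0$ denote the unit tangent vector at $0$.

\begin{thm}\label{thmIcos}
The motivic fundamental group of $\Pro^1\backslash\Ic$ with base point $\vec1_0$ is a pro-object of $\MT(R)$, and it generates this category. Equivalently, the motivic Galois group of $\MT(R)$ acts faithfully upon it.
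\end{thm}

Iterated integrals on $\Pro^1\backslash\Ic$ were studied by Au \cite{Au}, under the name of icosahedral multiple zeta values. Real iterated integrals with poles at powers of $\varphi$ were studied by Broadhurst \cite{Bh}.

\subsubsection{A Galois-theoretic statement}
Both theorems follow from the next one. Let $\Omega$ be the maximal pro-$5$ extension of $\Q(\zeta)$ unramified outside $5$.

\begin{thm}\label{thmGalois}
The group $\Gal(\Omega/\Q(\zeta))$ acts simply transitively on the set of pro-$5$ paths from $\varphi^{-1}$ to $\zeta$ on $\Pro^1\backslash\{0,1,\varphi,\infty\}$.
\end{thm}

A motivic relation between iterated integrals along $\gamma$ defines a function on paths which vanishes on the Galois orbit of $\gamma$. Transitivity therefore rules out all relations. We prove transitivity by a computation modulo $5$ which involves only Kummer characters. It reduces, for all weights at once, to the invertibility of a $2\times2$ matrix.

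\subsubsection{Roots of unity of higher order}
One might hope to recover the periods missing in (iii) by passing from $\mu_p$ to $\mu_{p^n}$, which introduces no new ramified primes. We show that this never succeeds.

\begin{thm}\label{thmTower}
Let $p\geq5$ be prime. There is an object of $\MT(\Z[\mu_p,1/p])$ whose base change to $\Z[\mu_{p^n},1/p]$ does not lie in the category generated by the motivic fundamental groupoid of $\G_m\backslash\mu_{p^n}$, for any $n\geq1$.
\end{thm}

\subsection{Applications}
Theorem \ref{thmBasis} has the following consequences.
\begin{itemize}
\item Every effective period of weight $n$ of a mixed Tate motive over $\Z[\zeta,1/5]$, and in particular over $\Z[1/5]$, is a rational linear combination of $3^n$ explicit convergent integrals. This applies to multiple polylogarithms at fifth roots of unity and to Broadhurst's multiple Landen values.
\item The ring $\Hc$ is the shuffle algebra on three letters. Hence it is the polynomial ring on the integrals \eqref{basis} indexed by Lyndon words \cite[\S6.1]{Re}.
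\item The period conjecture for $\MT(R)$ is equivalent to the linear independence over $\Q$ of the complex numbers obtained from \eqref{basis}, for all $n\geq 0$ together.
\end{itemize}

\subsection{Origin of the techniques}
Reduction modulo a prime was used to prove the independence of motivic iterated integrals in \cite{De2,Br1,Hi}. There it is applied to the motivic coaction, whereas we apply it to a Galois action. The operators which arise are sums of a geometric part and an arithmetic part. The idea of separating these two parts, and of deducing freeness from leading terms, appears in \cite[\S21]{Br2}. In our situation the arithmetic part contributes to the leading term, and we deal with it by Lazard elimination \cite{Re}.

The relation between Galois actions and motivic Lie algebras was developed in \cite{De1,HM}. Sharifi \cite{Sh} used it in the opposite direction to ours, to pass from the freeness of a Lie algebra to the faithfulness of a pro-$p$ Galois action. The proof of Theorem \ref{thmTower} consists in showing that Goncharov's obstruction \cite{Go1} survives in the tower.

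\subsection{Outlook}
The problem remains open for $p\geq7$. Our criterion for transitivity (Proposition \ref{propCriterion}) holds for any odd prime and any number of punctures. However, we do not know a configuration with good reduction outside $p$ which satisfies it and has enough punctures when $p\geq7$.

\subsection{Plan}
In \S\ref{sectNotation} we collect the facts we need about mixed Tate motives. Section \ref{sectLemma} contains a lemma of linear algebra. It is applied to Galois actions in \S\ref{sectGalois}, where Theorem \ref{thmGalois} is proved. These two sections make no use of motives. Theorems \ref{thmBasis} and \ref{thmIcos} are deduced in \S\ref{sectBasis} and \S\ref{sectIcos}. Theorem \ref{thmTower} is proved in \S\ref{sectTower}, independently of the others.

\section{Basic notation and reminders}\label{sectNotation}
All number fields $K$ are embedded in $\C$, and $G_K=\Gal(\overline{\Q}/K)$. Paths are composed from right to left. The subcategory generated by a family of objects in a Tannakian category is the smallest full subcategory which contains them and is stable under sums, tensor products, duals and subquotients.

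\subsection{Mixed Tate motives}\label{sectMT}
Let $\Or$ be a ring of $S$-integers in $K$. The following facts are in \cite[\S\S1--2]{DG}. In the category $\MT(\Or)$ one has
$$\mathrm{Ext}^1(\Q(0),\Q(1))=\Or^\times\otimes\Q,\qquad \mathrm{Ext}^1(\Q(0),\Q(n))=K_{2n-1}(K)\otimes\Q\quad(n\geq2),$$
and all groups $\mathrm{Ext}^2$ vanish. There is a canonical fiber functor $\omega=\bigoplus_n\omega_n$, where $\omega_n(M)=\mathrm{Hom}(\Q(-n),\gr^W_{2n}M)$. Its automorphism group is $G_\omega=U\rtimes\G_m$. The group $U$ is pro-unipotent, and its graded Lie algebra is free on the duals of the groups $\mathrm{Ext}^1(\Q(0),\Q(n))$. We write $\Ac=\bigoplus_n\Ac_n$ for its affine ring.

Let $\omega_B$ be the Betti fiber functor and $G_B$ its automorphism group. The $p$-adic realisation is a tensor functor to representations of $G_K$, with underlying fiber functor $\omega_B\otimes\Q_p$. It therefore defines a homomorphism
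\begin{equation}\label{GaltoGB}
G_K\To G_B(\Q_p).
\end{equation}

\subsection{Motivic periods}\label{sectPeriods}
Let $\Pe$ be the affine ring of the scheme $\mathrm{Isom}^\otimes(\omega,\omega_B)$. This scheme is a left $G_B$-torsor and a right $G_\omega$-torsor. Since $G_\omega$ is an extension of $\G_m$ by a pro-unipotent group, the torsor has a rational point. We fix one and call it $\tau_0$.

The ring $\Pe$ is spanned by the matrix coefficients
$$[M,f,v]:\ \tau\mapsto f(\tau v),\qquad f\in\omega_B(M)^\vee,\quad v\in\omega(M).$$
Let $\Hc_n$ be the span of those for which $W_{-1}M=0$ and $v\in\omega_n(M)$. Then $\Hc=\bigoplus_n\Hc_n$ is a graded subring of $\Pe$. If $\Lef\in\Hc_1$ is the motivic version of $2\pi i$, which is a matrix coefficient of $\Q(-1)$, then $\Pe=\Hc[\Lef^{-1}]$.

\subsection{Torsors of paths}\label{sectPaths}
Let $X=\A^1\backslash\{s_1,\ldots,s_r\}$ with distinct $s_i\in K$, and let $b,t\in X(K)$. Suppose that all the numbers $s_i-s_j$ (for $i\neq j$), $b-s_i$ and $t-s_i$ lie in $\Or^\times$. By \cite[\S\S3--4]{DG} there is an ind-object $\Or({}_t\Pi_b)$ of $\MT(\Or)$, with weights $\geq0$ and the following realisations.
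\begin{enumerate}
\item Its Betti realisation is the affine ring of the unipotent completion ${}_t\Pi^B_b$ of the set of homotopy classes of paths from $b$ to $t$ in $X(\C)$. These paths are Zariski dense in ${}_t\Pi^B_b$.
\item The space $\omega_n\Or({}_t\Pi_b)$ has a basis given by the words of length $n$ in the forms $du/(u-s_i)$.
\item Let ${}_tP_b$ be the set of pro-$p$ paths from $b$ to $t$ on $X_{\overline\Q}$. The natural map ${}_tP_b\to{}_t\Pi_b^B(\Q_p)$ is $G_K$-equivariant, where $G_K$ acts on the target through \eqref{GaltoGB}.
\end{enumerate}
The same construction applies when $b$ or $t$ is replaced by the unit tangent vector at one of the points $s_i$. For a path $\gamma$ and a linear combination of words $w$, one defines
$$\int_\gamma^\mm w=[\Or({}_t\Pi_b),\gamma,w]\ \in\Hc.$$
For every point $g$ of $G_B$, it follows from this definition that
\begin{equation}\label{orbitformula}
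\Big(\int_\gamma^\mm w\Big)(g\tau_0)=\tau_0(w)\big(g^{-1}\gamma\big).
\end{equation}

\subsection{The fifth cyclotomic field}\label{sectField}
The field $\Q(\zeta)$ has class number one. The group $R^\times$ is the direct product of $\mu_{10}$ and the free abelian group on $\varphi$ and $1-\zeta$. Hence
\begin{equation}\label{unitbasis}
\varphi,\qquad\zeta,\qquad1-\zeta
\end{equation}
form a basis of $R^\times/(R^\times)^5$, which injects into $\Q(\zeta)^\times/(\Q(\zeta)^\times)^5$. We shall use the identities
\begin{equation}\label{identities}
\varphi=-\zeta^2-\zeta^3,\qquad\varphi-1=\varphi^{-1}=\zeta+\zeta^4,\qquad1-\varphi^{-1}=\varphi^{-2},\qquad\zeta-\varphi=\zeta^2\varphi.
\end{equation}
The last holds because both sides are equal to $-1-\zeta^4$.

\begin{lem}\label{lemBound}
For the category $\MT(R)$ we have $\dim\Hc_n\leq3^n$.
\end{lem}
\begin{proof}
This is the bound of Deligne and Goncharov, and we recall its proof. The group $R^\times$ has rank two. By Borel's theorem, so does $K_{2n-1}(\Q(\zeta))$ for all $n\geq2$. Therefore
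$$\sum_{n\geq0}\dim\Ac_n\,s^n=\Big(1-\frac{2s}{1-s}\Big)^{-1}=\frac{1-s}{1-3s}.$$
Use $\tau_0$ to identify $\Pe$ with the affine ring of $G_\omega$. Let $W_{-1}M=0$ and $v\in\omega_n(M)$. The value of $[M,f,v]$ at $h\lambda$, for $h\in U$ and $\lambda\in\G_m$, is $\lambda^nf(\tau_0hv)$. The function $h\mapsto f(\tau_0hv)$ lies in $\Ac_0\oplus\cdots\oplus\Ac_n$, and this space has dimension $3^n$.
\end{proof}

\section{A lemma on tensor algebras}\label{sectLemma}
Let $k$ be a field, and let $H=kx\oplus W$ be a finite-dimensional vector space, where $x\neq0$. Let $T$ be the tensor algebra on $H$. For $v\in T$, write $L_v$ for left multiplication by $v$. In degree two we have
$$[H,H]=[x,W]\oplus[W,W].$$
Let $D$ be a derivation of $T$ such that $D(H)\subset[H,H]$. There is a unique endomorphism $\theta$ of $W$ such that
\begin{equation}\label{thetadef}
\big(D+\ad(x)\big)(w)\equiv[x,\theta w]\pmod{[W,W]}\qquad\text{for all }w\in W.
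\end{equation}
Define an algebra homomorphism $\rho:T\to\mathrm{End}_k(T)$ by
$$\rho(x)=L_x+D,\qquad\rho(w)=L_w\quad(w\in W).$$
Let $\Theta:T\to T$ be the degree-preserving linear map $v\mapsto\rho(v)(1)$.

\begin{lem}\label{lemTheta}
If $\theta$ is invertible, then $\Theta$ is bijective.
\end{lem}
\begin{proof}
Give $T$ a second grading, the $W$-degree, for which $x$ has degree $0$ and $W$ has degree $1$. Let $D_0$ be the derivation defined by
$$D_0(x)=0,\qquad D_0(w)=[x,\theta w-w]\quad(w\in W).$$
It preserves the $W$-degree. The derivation $D-D_0$ maps $x$ into $[H,H]$ and $W$ into $[W,W]$, so it strictly increases the $W$-degree.

Define $\rho_0$ and $\Theta_0$ as above, with $D_0$ in place of $D$. Then $\Theta_0$ preserves the $W$-degree, and $\Theta-\Theta_0$ strictly increases it. Since the graded pieces of $T$ are finite-dimensional, it suffices to show that $\Theta_0$ is surjective.

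Put $\delta=D_0+\ad(x)$. For all $v\in T$ we have $[\rho_0(x),L_v]=L_{\delta(v)}$. Since $\delta(x)=0$, the derivation $\delta$ commutes with $\ad(x)$. Together with $\delta(w)=[x,\theta w]$, this gives $\delta^n(w)=\ad(x)^n(\theta^nw)$. Hence
$$\rho_0\big(\ad(x)^nw\big)=L_{\ad(x)^n(\theta^nw)}\qquad\text{for all }w\in W,\ n\geq0.$$
Moreover $\rho_0(x^m)(1)=x^m$, because $D_0(x)=0$. It follows that $\Theta_0$ acts by
$$\ad(x)^{n_1}(w_1)\cdots\ad(x)^{n_d}(w_d)\,x^m\ \longmapsto\ \ad(x)^{n_1}(\theta^{n_1}w_1)\cdots\ad(x)^{n_d}(\theta^{n_d}w_d)\,x^m.$$
The elements on the left span $T$, as one sees by moving each letter $x$ to the right using $xv=[x,v]+vx$. Since $\theta$ is invertible, those on the right also span $T$.
\end{proof}

\section{Galois action on pro-$p$ paths}\label{sectGalois}
In \S\ref{sectFirstOrder} and \S\ref{sectCriterion}, $p$ is an odd prime and $K$ is a number field containing $\mu_p$. Let $X=\A^1\backslash\{s_1,\ldots,s_r\}$ with distinct $s_i\in K$, and let $b,t\in X(K)$. For $\sigma\in G_K$ and $\alpha\in K^\times$, define the Kummer character $\kappa_\sigma(\alpha)\in\F_p$ by
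$$\sigma(\alpha^{1/p})=e^{2\pi i\kappa_\sigma(\alpha)/p}\,\alpha^{1/p}.$$
Note that $\kappa_\sigma(-1)=0$.

\subsection{The action to first order}\label{sectFirstOrder}
Let $H=H_1(X(\C);\F_p)$. It has a basis $e_1,\ldots,e_r$, where $e_i$ is a small positive loop around $s_i$. Let $T$ be the tensor algebra on $H$. The group $G_K$ acts on $H$ through the cyclotomic character $\chi$, and hence trivially.

\subsubsection{Loops}
For $q\in X(K)$, let $\pi_q$ be the pro-$p$ fundamental group of $X_{\overline\Q}$ at $q$. It is a free pro-$p$ group of rank $r$. Let $J$ be the augmentation ideal of $\Lambda_q=\F_p[[\pi_q]]$. The graded ring $\bigoplus_nJ^n/J^{n+1}$ is canonically isomorphic to $T$.

Every $\sigma\in G_K$ acts trivially on this graded ring, so $\sigma-1$ maps $J^n$ to $J^{n+1}$. Let $D^q_\sigma:T\to T$ be the induced operator of degree one. It is a derivation, since
$$(\sigma-1)(vv')=(\sigma-1)(v)\,\sigma(v')+v\,(\sigma-1)(v').$$
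The following formulae are well known. We include a proof in order to fix the signs.

\begin{lem}\label{lemKummer}
(i) Let $\eta$ be a pro-$p$ path from $q$ to $q'$, where $q,q'\in X(K)$. The class of $\eta^{-1}\sigma(\eta)\in\pi_q$ in $H$ is
$$\sum_j\kappa_\sigma\Big(\frac{q'-s_j}{q-s_j}\Big)e_j.$$
(ii) For all $i$,
$$D^q_\sigma(e_i)=\sum_{j\neq i}\kappa_\sigma\Big(\frac{s_i-s_j}{q-s_j}\Big)[e_i,e_j].$$
\end{lem}
\begin{proof}
(i) The coefficient of $e_j$ can be read off from the covering obtained by extracting a $p$th root of $u-s_j$. Let $\alpha$ be a $p$th root of $q-s_j$, and let $\beta=\eta(\alpha)$, which is a $p$th root of $q'-s_j$. On fibers, $\sigma(\eta)$ acts by $\sigma\circ\eta\circ\sigma^{-1}$. It therefore sends $\alpha$ to $e^{2\pi ic/p}\beta$, where $c=\kappa_\sigma(q'-s_j)-\kappa_\sigma(q-s_j)$.

(ii) Let $\eta$ be a path from $q$ to the unit tangent vector at $s_i$, and let $\ell$ be the positive loop around $s_i$ based at that vector. One has $\sigma(\ell)=\ell^{\chi(\sigma)}$ \cite[\S15]{De1}. Put $h=\eta^{-1}\ell\eta$ and $g=\eta^{-1}\sigma(\eta)$. Then
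$$\sigma(h)=g^{-1}h^{\chi(\sigma)}g.$$
For $j\neq i$, the covering used in (i) is unramified at $s_i$. The same computation shows that the coefficient of $e_j$ in the class $\overline g\in H$ is $\kappa_\sigma((s_i-s_j)/(q-s_j))$.

Since $\chi(\sigma)\equiv1\pmod p$, we have $h^{\chi(\sigma)}\equiv h$ modulo $J^p\subset J^3$. Thus $\sigma(h)-h$ is congruent modulo $J^3$ to
$$g^{-1}hg-h=g^{-1}\big((h-1)(g-1)-(g-1)(h-1)\big).$$
Its class in $J^2/J^3$ is $[e_i,\overline g]$.
\end{proof}

\subsubsection{Paths}
Fix $\gamma\in{}_tP_b$, and let $M=\F_p[[{}_tP_b]]=\gamma\Lambda_b$. It is complete for the filtration by the submodules $\gamma J^n$, and we identify its associated graded module with $T$. The group $G_K$ acts trivially on the latter, so it acts on $M$ and ${}_tP_b$ through a pro-$p$ quotient.

Write $\sigma(\gamma)=\gamma f_\sigma$. By Lemma \ref{lemKummer}(i), the class of $f_\sigma$ in $H$ is
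\begin{equation}\label{asigma}
a_\sigma=\sum_j\kappa_\sigma\Big(\frac{t-s_j}{b-s_j}\Big)e_j.
\end{equation}
Since $\sigma(\gamma v)=\gamma f_\sigma\sigma(v)$ for $v\in\Lambda_b$, the operator of degree one induced by $\sigma-1$ on $\gr\,M=T$ is
\begin{equation}\label{xisigma}
L_{a_\sigma}+D^b_\sigma.
\end{equation}
The two terms are its geometric and arithmetic parts. From \eqref{asigma} and Lemma \ref{lemKummer}(ii) we also obtain
\begin{equation}\label{changebase}
D^b_\sigma+\ad(a_\sigma)=D^t_\sigma.
\end{equation}

\subsection{A criterion for transitivity}\label{sectCriterion}

\begin{prop}\label{propCriterion}
Let $\sigma_1,\ldots,\sigma_r\in G_K$. Put $x=a_{\sigma_1}$, and let $W$ be the span of $a_{\sigma_2},\ldots,a_{\sigma_r}$. Assume that:
\begin{enumerate}
\item[(a)] $a_{\sigma_1},\ldots,a_{\sigma_r}$ form a basis of $H$;
\item[(b)] $D^b_{\sigma_i}=0$ for $2\leq i\leq r$;
\item[(c)] the endomorphism $\theta$ of $W$ defined by $D^t_{\sigma_1}(w)\equiv[x,\theta w]$ modulo $[W,W]$ is invertible.
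\end{enumerate}
Let $\FF$ be the free pro-$p$ group on $g_1,\ldots,g_r$, and let $g_i$ act on ${}_tP_b$ as $\sigma_i$. Then $\FF$ acts simply transitively on ${}_tP_b$. In particular, $G_K$ acts transitively.
\end{prop}
\begin{proof}
The orbit map $g\mapsto g(\gamma)$ extends to a continuous linear map
$$\Psi:\F_p[[\FF]]\To M.$$
It sends the $n$th power of the augmentation ideal into $\gamma J^n$. The graded ring associated to $\F_p[[\FF]]$ is free on the classes of the $g_i-1$. By (a), we may identify it with $T$ by sending $g_i-1$ to $a_{\sigma_i}$.

By \eqref{xisigma} and (b), the element $x$ then acts on $\gr\,M$ by $L_x+D^b_{\sigma_1}$, and each $w\in W$ acts by $L_w$. Therefore $\gr\,\Psi$ is the map $\Theta$ of \S\ref{sectLemma}, for $D=D^b_{\sigma_1}$. This derivation maps $H$ into $[H,H]$ by Lemma \ref{lemKummer}(ii). By \eqref{changebase}, the endomorphism in (c) is the one defined in \eqref{thetadef}. Lemma \ref{lemTheta} shows that $\gr\,\Psi$ is bijective. Both filtrations are complete and separated, so $\Psi$ is bijective.

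The orbit map is the restriction of $\Psi$ to $\FF$, and is therefore injective. Let $N$ be an open normal subgroup of $\pi_b$. Since $\Psi$ is surjective, the image of the orbit of $\gamma$ in the finite set ${}_tP_b/N$ spans the vector space $\F_p[{}_tP_b/N]$. It must then be the whole of ${}_tP_b/N$. Thus the orbit is dense. It is also compact, so it is equal to ${}_tP_b$.
\end{proof}

\subsection{The case $p=5$}\label{sectComputation}
Now take $p=5$, $K=\Q(\zeta)$, and
\begin{equation}\label{config}
(s_1,s_2,s_3)=(0,1,\varphi),\qquad b=\varphi^{-1},\qquad t=\zeta.
\end{equation}
By \eqref{identities}, the differences between these points are given by the following table.
$$
\begin{array}{|c||c|c|c|c|c|}\hline
j& s_1-s_j&s_2-s_j&s_3-s_j&b-s_j&t-s_j\\ \hline
1&0&1&\varphi&\varphi^{-1}&\zeta\\
2&-1&0&\varphi^{-1}&-\varphi^{-2}&-(1-\zeta)\\
3&-\varphi&-\varphi^{-1}&0&-1&\zeta^2\varphi\\ \hline
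\end{array}
$$
All the non-zero entries lie in $R^\times$. By \S\ref{sectField} and Kummer theory, we can choose $\sigma_1,\sigma_2,\sigma_3\in G_K$ such that $\kappa_{\sigma_1},\kappa_{\sigma_2},\kappa_{\sigma_3}$ restrict to the basis dual to \eqref{unitbasis}.

\begin{lem}\label{lemCheck}
These elements satisfy the hypotheses of Proposition \ref{propCriterion}.
\end{lem}
\begin{proof}
(a) The three ratios $(t-s_j)/(b-s_j)$ are $\zeta\varphi$, $(1-\zeta)\varphi^2$ and $-\zeta^2\varphi$. Writing $x,y,z$ for $a_{\sigma_1},a_{\sigma_2},a_{\sigma_3}$, formula \eqref{asigma} gives
$$x=e_1+2e_2+e_3,\qquad y=e_1+2e_3,\qquad z=e_2.$$
These form a basis of $H$, since
\begin{equation}\label{inverse}
e_2=z,\qquad e_3=-x+y+2z,\qquad e_1=y-2e_3.
\end{equation}

(b) For $i\neq j$, the ratio $(s_i-s_j)/(b-s_j)$ is a power of $\varphi$ up to sign. It is annihilated by $\kappa_{\sigma_2}$ and $\kappa_{\sigma_3}$. So $D^b_{\sigma_2}=D^b_{\sigma_3}=0$ by Lemma \ref{lemKummer}(ii).

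(c) The character $\kappa_{\sigma_1}$ picks out the exponent of $\varphi$ in each entry of the table. Lemma \ref{lemKummer}(ii) gives
$$D^t_{\sigma_1}(e_1)=0,\qquad D^t_{\sigma_1}(e_2)=-2[e_2,e_3],\qquad D^t_{\sigma_1}(e_3)=[e_3,e_1]-[e_3,e_2].$$
The space $W$ is spanned by $y$ and $z$. By \eqref{inverse}, we have $[e_3,e_1]=[e_3,y]$ and $e_3\equiv-x$ modulo $W$. Therefore, modulo $[W,W]$,
\begin{align*}
D^t_{\sigma_1}(y)&=2[e_3,y]-2[e_3,z]\equiv[x,-2y+2z],\\
D^t_{\sigma_1}(z)&=2[e_3,z]\equiv[x,-2z].
\end{align*}
Thus $\theta(y)=-2y+2z$ and $\theta(z)=-2z$. The determinant of $\theta$ is $4$, which is non-zero in $\F_5$.
\end{proof}

\subsection{Proof of Theorem \ref{thmGalois}}
By the table, the curve $X$ and its points $b,t$ have good reduction outside $5$. The action of $G_K$ on ${}_tP_b$ is therefore unramified outside $5$ \cite[Exp.~XIII]{SGA}. It factors through a pro-$5$ group, and hence through $\Gal(\Omega/K)$.

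Since $K$ has class number one, the maximal elementary abelian subextension of $\Omega/K$ is generated by the fifth roots of the elements \eqref{unitbasis}. So the images of $\sigma_1,\sigma_2,\sigma_3$ generate the pro-$5$ group $\Gal(\Omega/K)$. The orbit map of $\gamma$ thus factors as
$$\FF\To\Gal(\Omega/K)\To{}_tP_b,$$
where the first arrow is surjective. The composite is bijective by Proposition \ref{propCriterion} and Lemma \ref{lemCheck}. Therefore both arrows are bijective. \qed

\begin{rem}
The argument also recovers the classical fact that $\Gal(\Omega/K)$ is a free pro-$5$ group of rank three.
\end{rem}

\section{A basis of motivic periods}\label{sectBasis}
We keep the configuration \eqref{config}. By the table in \S\ref{sectComputation}, the results of \S\ref{sectPaths} apply to it over the ring $R$. Let $\gamma$ be a path from $b$ to $t$ in $X(\C)$.

\subsection{Proof of Theorem \ref{thmBasis}}
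Let $w$ be a rational linear combination of words such that $\int^\mm_\gamma w=0$. Consider the regular function $F=\tau_0(w)$ on ${}_t\Pi_b^B$. By \eqref{orbitformula}, it vanishes on the orbit of $\gamma$ under $G_B(\Q_5)$. By \S\ref{sectPaths}(3), it vanishes in particular on the image of the orbit of $\gamma$ in ${}_tP_b$ under $G_K$.

By Theorem \ref{thmGalois}, this orbit is the whole of ${}_tP_b$. So $F$ vanishes on every topological path from $b$ to $t$. These are Zariski dense, whence $F=0$ and $w=0$.

The $3^n$ elements \eqref{basis} of $\Hc_n$ are therefore linearly independent. By Lemma \ref{lemBound}, they form a basis. \qed

\subsection{The orbit of a path}

\begin{cor}\label{corStab}
The stabiliser of $\gamma$ in the motivic Galois group $G_B$ of $\MT(R)$ is trivial. In particular, $\Or({}_t\Pi_b)$ generates $\MT(R)$.
\end{cor}
\begin{proof}
Let $g$ be a point of $G_B$, with values in any $\Q$-algebra, which fixes $\gamma$. By \eqref{orbitformula} and Theorem \ref{thmBasis}, every element of $\Hc$ takes the same value at $g\tau_0$ and at $\tau_0$. Since $\Pe=\Hc[\Lef^{-1}]$, we have $g\tau_0=\tau_0$, and so $g=1$.

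It follows that $G_B$ acts faithfully on the affine ring of ${}_t\Pi_b^B$. By Tannaka duality, this is equivalent to the second statement.
\end{proof}

\begin{rem}
Theorem \ref{thmBasis} identifies $\mathrm{Spec}\,\Hc$ with the scheme of all group-like power series in three non-commuting variables, and $\mathrm{Spec}\,\Pe$ with the open subscheme where $\Lef$ is invertible. Thus there is no analogue here of the associator or double shuffle equations. When $\gamma$ is the straight line, one has
$$\int_\gamma^\mm\frac{du}{u}-\int_\gamma^\mm\frac{du}{u-\varphi}=\frac{3}{10}\,\Lef.$$
\end{rem}

\section{The icosahedron}\label{sectIcos}
Let $Y=\Pro^1\backslash\Ic$.

\subsection{Good reduction}
The finite points of $\Ic$ are the roots of the polynomial
$$u\,(u^5-\varphi^{-5})(u^5+\varphi^5)=u\,(u^{10}+11u^5-1).$$
The quadratic $v^2+11v-1$ has discriminant $125$ and constant term $-1$. Hence the polynomial above is separable modulo every prime other than $5$, and the differences of its roots lie in $R^\times$.

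By \S\ref{sectPaths}, the fundamental groupoid of $Y$, based at the unit tangent vectors at the finite points of $\Ic$, is a pro-object of $\MT(R)$. This proves the first assertion of Theorem \ref{thmIcos}.

\subsection{A change of coordinate}
Consider the M\"obius transformation
$$m(u)=-\varphi\,\frac{u+\zeta^3}{u+\zeta^2}.$$
Using \eqref{identities} one finds the following values.
$$
\begin{array}{|c||c|c|c|c|c|c|}\hline
u&\infty&0&1&\varphi&b=\varphi^{-1}&t=\zeta\\ \hline
m(u)&-\varphi&-\varphi\zeta&-\varphi\zeta^3&-\varphi\zeta^4&-\varphi\zeta^2&\varphi^{-1}\zeta^3\\ \hline
\end{array}
$$
All six lie in $\Ic$. Therefore $m^{-1}$ embeds $Y$ as an open subset of $X=\Pro^1\backslash\{0,1,\varphi,\infty\}$, and the punctures $m(b)$, $m(t)$ of $Y$ are filled in by the points $b$, $t$ of $X$.

Let $v_b$, $v_t$ be the unit tangent vectors at $m(b)$, $m(t)$. The embedding induces a morphism of torsors of paths
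\begin{equation}\label{fillin}
{}_{v_t}\Pi_{v_b}(Y)\To{}_t\Pi_b(X).
\end{equation}
It is compatible with all realisations. Since the realisation functor is fully faithful \cite[\S2]{DG}, it is a morphism in $\MT(R)$. It is unchanged if one composes a path with an element of the local monodromy group at either endpoint, because small loops around $b$ and $t$ are contractible in $X$.

\subsection{Proof of Theorem \ref{thmIcos}}
Let $N\subset G_B$ be the kernel of the action on the Betti unipotent fundamental group of $Y$ at $\vec1_0$. We must show that $N$ is trivial. It acts trivially on $H_1(Y)\cong\Q(1)^{11}$, so it is pro-unipotent. It therefore suffices to show that every $g\in N(\Q)$ is the identity.

Let $c\in\{b,t\}$, and choose a path $\eta_c$ in $Y(\C)$ from $\vec1_0$ to $v_c$. Let $\ell_c$ be the small loop around $m(c)$ based at $v_c$. The one-parameter group through $\ell_c$ is a copy of $\Q(1)$, so $g$ fixes $\ell_c$. By the definition of $N$, it also fixes $\eta_c^{-1}\ell_c\eta_c$. Hence $g(\eta_c)\eta_c^{-1}$ commutes with $\ell_c$.

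Now $\ell_c$ belongs to a basis of the free group $\pi_1(Y(\C),v_c)$. Its centraliser in the unipotent completion is thus the one-parameter group through it. It follows that
$$g(\eta_c)=\ell_c^{\lambda_c}\eta_c\qquad\text{for some }\lambda_c\in\Q.$$
Consequently $g$ sends $\eta_t\eta_b^{-1}$ to $\ell_t^{\lambda_t}\eta_t\eta_b^{-1}\ell_b^{-\lambda_b}$. These two paths have the same image under \eqref{fillin}. So $g$ fixes a topological path from $b$ to $t$ in $X(\C)$, and $g=1$ by Corollary \ref{corStab}. \qed

\section{Roots of unity of $p$-power order}\label{sectTower}
Let $p\geq5$. For $n\geq1$, let $\Ac^{(n)}$ be the Hopf algebra of \S\ref{sectMT} for the ring $\Z[\mu_{p^n},1/p]$. Put
$$E_n=\Ac^{(n)}_1=\Z[\mu_{p^n},1/p]^\times\otimes\Q.$$
Write $[\alpha]\in E_n$ for the class of a unit $\alpha$, and set $[0]=0$. The reduced coproduct, followed by the projection $E_n\otimes E_n\to\bigwedge^2E_n$, defines a map
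$$\partial:\Ac^{(n)}_2\To{\textstyle\bigwedge^2}E_n.$$
It vanishes on products and is compatible with base change. It is surjective, because the graded Lie algebra of $U$ is free.

\subsection{Cyclotomic periods in weight two}
The subcategory generated by the fundamental groupoid of $\G_m\backslash\mu_{p^n}$, based at unit tangent vectors, corresponds to a Hopf subalgebra $\mathcal C^{(n)}\subset\Ac^{(n)}$. As an algebra, it is generated by the classes $I(a_0;a_1,\ldots,a_k;a_{k+1})$ of motivic iterated integrals with all $a_i\in\{0\}\cup\mu_{p^n}$ \cite{Go2}. In weight one,
$$I(a_0;a_1;a_2)=[a_2-a_1]-[a_0-a_1].$$
In weight two, Goncharov's coproduct formula \cite{Go2} gives, up to a global sign,
\begin{align*}
\partial I(a_0;a_1,a_2;a_3)&=I(a_1;a_2;a_3)\wedge I(a_0;a_1;a_3)+I(a_0;a_1;a_2)\wedge I(a_0;a_2;a_3)\\
&=\langle a_1,a_2,a_3\rangle-\langle a_0,a_1,a_2\rangle,
\end{align*}
where
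$$\langle a,a',a''\rangle=[a-a']\wedge[a'-a'']+[a'-a'']\wedge[a''-a]+[a''-a]\wedge[a-a'].$$
This expression vanishes if two of its arguments coincide or if one of them is $0$. Therefore $\partial\mathcal C^{(n)}_2$ is contained in the span of the elements
\begin{equation}\label{triangle}
\big([1-\epsilon_2]-[1-\epsilon_1]\big)\wedge\big([1-\epsilon_3]-[1-\epsilon_1]\big),
\end{equation}
where $\epsilon_i\in\mu_{p^n}\backslash\{1\}$ and $\epsilon_1\epsilon_2\epsilon_3=1$. Note that \eqref{triangle} is alternating in $\epsilon_1,\epsilon_2,\epsilon_3$.

\subsection{Taking norms}
Let $\Nm:E_n\to E_1$ be $p^{1-n}$ times the norm from $\Q(\mu_{p^n})$ to $\Q(\mu_p)$. It is the identity on $E_1$. If $\epsilon$ has order $p^j$ with $j\geq1$, then
\begin{equation}\label{norm}
\Nm[1-\epsilon]=p^{1-j}\big[1-\epsilon^{p^{j-1}}\big].
\end{equation}
Let $E_1^0=\Z[\mu_p]^\times\otimes\Q$. It is a hyperplane in $E_1$, of dimension $(p-3)/2\geq1$.

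\begin{lem}\label{lemNorm}
The map $\bigwedge^2\Nm$ sends $\partial\mathcal C^{(n)}_2$ into $\bigwedge^2E^0_1$.
\end{lem}
\begin{proof}
Consider an element \eqref{triangle}. Suppose first that $\epsilon_1,\epsilon_2,\epsilon_3$ have the same order. By \eqref{norm}, the three elements $\Nm[1-\epsilon_i]$ have the same valuation at the prime above $p$. Their differences lie in $E^0_1$, as required.

Otherwise, since $\epsilon_1\epsilon_2\epsilon_3=1$, the largest order $p^j$ is attained by exactly two of them, say $\epsilon_1$ and $\epsilon_2$. Then $\epsilon_1^{p^{j-1}}$ and $\epsilon_2^{p^{j-1}}$ are inverse to each other. Since $[1-\epsilon^{-1}]=[1-\epsilon]$, formula \eqref{norm} gives $\Nm[1-\epsilon_1]=\Nm[1-\epsilon_2]$. So \eqref{triangle} maps to zero.
\end{proof}

\subsection{Proof of Theorem \ref{thmTower}}
Choose a non-zero $e\in E_1^0$, and an element $\xi\in\Ac_2^{(1)}$ such that $\partial\xi=[p]\wedge e$. Let $M$ be an object of $\MT(\Z[\mu_p,1/p])$ of which $\xi$ is a matrix coefficient.

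Suppose that, for some $n$, the base change of $M$ lies in the category generated by the fundamental groupoid of $\G_m\backslash\mu_{p^n}$. Then the image of $\xi$ lies in $\mathcal C^{(n)}_2$. Since $\Nm$ is the identity on $E_1$, Lemma \ref{lemNorm} implies that $[p]\wedge e\in\bigwedge^2E^0_1$. This is false, because $[p]\notin E_1^0$. \qed

\end{document}
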